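# Infinitely Many Solutions of the Scalar Curvature Equation on $S^n$ from a Single Degenerate Saddle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge5$ we show that one isolated critical point of the prescribed function can force the conformal scalar curvature equation on $S^n$ to have infinitely many solutions. The point is a saddle with negative semi-definite Hessian, flat of order $\ell>2(n-2)/(n-4)$ along the kernel of the Hessian. The condition involves only a finite jet at that point. The solutions blow up only there, and the number of bubbles tends to infinity. In dimensions five and six we prove that below this exponent each blow-up point carries one bubble and the volume is bounded, so the exponent cannot be lowered there.

**MS Classification:** Primary 35J60; Secondary 35B44, 53C21.

## § 1. Introduction.

This article concerns blow-up and multiplicity for the prescribed scalar curvature equation

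$$\Delta_1u-\frac{n(n-2)}4\,u+\frac{n-2}{4(n-1)}\,\mathcal K\,u^{p}=0,\qquad u>0\quad\text{on } S^n. \tag{1.1}$$

Here $n\ge5$, $p=\frac{n+2}{n-2}$, $\Delta_1$ is the standard Laplacian, and $\mathcal K$ is a fixed smooth function. Suppose $\mathcal K(P)>0$. Stereographic projection from $-P$ sends $P$ to the origin. After multiplying the unknown by a constant, (1.1) becomes

$$\Delta v+n(n-2)\,K\,v^p=0\quad\text{in }\mathbb R^n,\qquad K=\mathcal K/\mathcal K(P). \tag{1.2}$$

The volume of the conformal metric is a constant multiple of $\int v^{p+1}$.

**§ 1a. Simple and non-isolated blow-up.** When $K\equiv1$, equation (1.2) is solved by the bubbles

$$U_{\lambda,\xi}(y)=\left(\frac{\lambda}{\lambda^2+|y-\xi|^2}\right)^{\frac{n-2}2}. \tag{1.3}$$

A blow-up point of a sequence $\{v_i\}$ is *simple* if $v_i$ is comparable to one bubble in a fixed ball. It is *isolated* if, in a fixed ball and for some points $y_i$,

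$$v_i(y)\le C\,|y-y_i|^{-\frac{n-2}2}. \tag{1.4}$$

Leung [Le1] gives refined estimates for simple blow-ups. He also notes that a positive $\mathcal K$ with finitely many critical points allows only finitely many blow-up points. We ask what can happen at one of them.

Li [Li1, Li2] proved that blow-ups are simple when $\mathcal K$ is flat to order $n-2$. Chen and Lin [CL1] proved that they are isolated under hypotheses which make $|\nabla\mathcal K|$ comparable to one power of the distance to the critical point. They also proved compactness on $S^5$ for Morse functions with $\Delta_1\mathcal K\ne0$ at critical points [CL3].

In the other direction, Chen and Lin [CL2] found blow-up with unbounded volume for symmetric functions when $n\ge7$. Leung [Le2] built non-isolated blow-ups for specially designed functions of finite smoothness. Wei and Yan [WY] obtained infinitely many solutions for radial functions with a sphere of local maxima. See [PWW] for an extension, and [JP] for a counterexample at flatness $n-2$ and for a non-symmetric extension due to Li, Wei and Yang. Arbitrarily many solutions for functions close to a constant are found in [ABE]. As far as I know, every earlier construction of infinitely many solutions for a fixed $\mathcal K$ uses symmetry or infinitely many critical points.

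**§ 1b. Description of the main result.** Three conditions enter, all local at $P$.

**I)** *The shape of $K$.* There are smooth coordinates $(\zeta,x)\in\mathbb R^{n-m}\times\mathbb R^m$ centered at $P$, with $1\le m\le n-1$, in which

$$K=1-|\zeta|^2+\hat g(x),\qquad \hat g(x)=g(x)+O(|x|^{\ell+1}). \tag{1.5}$$

Here $g$ is a homogeneous polynomial of degree $\ell\ge3$ with $\nabla g(x)\neq0$ for $x\ne0$. By the splitting lemma, this is a condition on a finite jet of $\mathcal K$. It makes $P$ an isolated critical point with $\Delta K(0)<0$.

**II)** *The ascending directions.*

$$\Omega=\{|x|=1:\ g(x)>0\}\ \text{ is non-empty and has non-zero reduced cohomology over some field.} \tag{1.6}$$

This holds if $g$ is positive somewhere and $\nabla g$ has non-zero degree at $0$. For $m=1$ it says that $\ell$ is even and $g>0$ off the origin.

**III)** *The order of flatness.*

$$\ell>\ell_n:=\frac{2(n-2)}{n-4}. \tag{1.7}$$

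**Main Theorem 1.8.** *Let $n\ge5$, $\mathcal K\in C^\infty(S^n)$ and $\mathcal K(P)>0$. Assume* (1.5)–(1.7). *Then* (1.1) *has infinitely many solutions. More precisely, there are solutions $v_i$ with the following properties.*

(a) *$v_i=(1+o(1))\sum_{j=1}^{k_i}U_{\lambda_{ij},\xi_{ij}}$ uniformly on $\mathbb R^n$, where $\sum_j\lambda_{ij}+\max_j|\xi_{ij}|\to0$. Thus $P$ is the only blow-up point.*

(b) *$k_i\to\infty$, and the volume tends to infinity.*

(c) *The blow-up is not isolated.*

Apart from smoothness, nothing is assumed away from $P$. In particular $\mathcal K$ may change sign.

**§ 1c. Necessity of the condition on $\ell$.** As motivation, spread $k$ bubbles of scale $\lambda$ over a length $R$ along an ascending direction. Their energy per bubble behaves like $\lambda^2-R^\ell-(k\lambda/R)^{n-2}$. The three terms balance when $\lambda^2\approx k^{-\gamma}$, where

$$\frac1\gamma=\frac1{\ell_n}-\frac1\ell=\frac12-\frac1{n-2}-\frac1\ell. \tag{1.9}$$

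So the chain shrinks to $P$ as $k\to\infty$ exactly when (1.7) holds. In that case $\gamma>2$.

The next theorem shows that the thresholds $\ell_5=6$ and $\ell_6=4$ are real. Note that (1.5) implies its gradient hypothesis near $P$, with the same $\ell$.

**Theorem 1.10.** *Let $n=5$ or $6$, and let $\mathcal K>0$ be smooth with a finite critical set $\mathcal Z$. Suppose $|\nabla\mathcal K|\ge c\,\mathrm{dist}(\cdot,\mathcal Z)^{\ell-1}$ for some $\ell<\ell_n$. Then, modulo a subsequence, any sequence of solutions satisfies*

$$v_i\le C\big(U_{\lambda_i,y_i}+\lambda_i^{(6-n)/2}\big)$$

*near each blow-up point, for some $\lambda_i\to0$ and points $y_i$. The volumes of all solutions are bounded. If $n=5$ and $\Delta_1\mathcal K\neq0$ on $\mathcal Z$, the set of solutions is compact in $C^2(S^5)$.*

We do not treat $\ell=\ell_n$ or indefinite Hessians. For $n\ge7$, condition (1.7) excludes only $\ell=3$ in dimensions seven and eight, and we leave those cases open.

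**§ 1d. Key features of the proof.** There is no small parameter, so we let the number of bubbles be large, as in [WY]. Without symmetry we must allow arbitrary configurations, including bubble towers. Three estimates make this possible.

- The first is a pointwise reduction whose constants do not depend on the number of bubbles (§ 2). Weighted maximum norms appear in [WY] for polygons and in [DSW] for a fixed number of bubbles.
- The second is a Pohozaev formula for Lipschitz vector fields (§ 3b).
- The third is a vector field that keeps a min-max deformation inside the range of the reduction (§ 4c). Weighting bubbles by their scale goes back to Bahri [Ba].

The linking in § 5 uses the nested cycles familiar from configuration spaces [FH]. The topological use of many bubbles is due to Bahri and Coron [BC]. Clusters held open by an external force occur, with a small parameter and finitely many peaks, in [KW] and [AB].

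**§ 1e. Examples.** On $S^n\subset\mathbb R^{n+1}$, with $P=(0,\dots,0,1)$, take

$$\mathcal K(w)=c_0+w_1^{\ell}-w_2^2-\dots-w_n^2,\qquad c_0>0.$$

Main Theorem 1.8 applies with $\ell=8$ for $n=5$, with $\ell=6$ for $n=6$, and with $\ell=4$ for $n\ge7$. It still applies after adding any smooth function which is $O(|w-P|^{\ell+1})$. This singularity has codimension $\ell-2$. So for $n\ge7$, infinite multiplicity occurs stably in two-parameter families of functions. For $n\ge9$ one may also take the monkey saddle $g=\mathrm{Re}\,(x_1+ix_2)^3$.

**§ 1f. Conventions.**

$\bullet_1$ We write $N=n-2$ and $G=n(n-2)(-\Delta)^{-1}$, with kernel $G(y,y')=c_n|y-y'|^{-N}$. Solutions coming from $S^n$ satisfy $v=G(Kv^p)$. Continuous functions on $\mathbb R^n\cup\{\infty\}$ form the space $C(S^n)$.

$\bullet_2$ Positive constants $C,c$ may change from line to line. They do not depend on the number of bubbles, unless written $C_k$ or unless that number is assumed bounded.

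$\bullet_3$ In §§ 2–3, $o(1)$ tends to zero with $\max_j(\lambda_j+|\xi_j|)+B$, uniformly in the number of bubbles. The total interaction $B$ is defined in § 2a, and this quantity is always assumed small.

## § 2. Sums of many bubbles.

**§ 2a. One bubble and two bubbles.** A configuration is $\mathbf z=(z_1,\dots,z_k)$, with $z_j=(\lambda_j,\xi_j)$. Put

$$U_j=U_{\lambda_j,\xi_j},\quad \sigma=\sum_jU_j,\quad t_j=\frac{\sigma-U_j}{U_j},\quad \omega=\int U_j^{p+1},\quad d\mu_j=\omega^{-1}U_j^{p+1}dy .$$

Define $Y_j=(Y_{j0},\dots,Y_{jn})$ by $\lambda_j\nabla_{z_j}U_j=\frac N2Y_jU_j$. These are the first spherical harmonics of the round metric $U_j^{4/N}|dy|^2$. We have

$$G(U_j^p)=U_j,\qquad G(pU_j^pY_j)=U_jY_j,\qquad \int Y_{ja}Y_{jb}\,d\mu_j=\frac{\delta_{ab}}{n+1}.$$

The operator $G_jf=U_j^{-1}G(U_j^pf)$ is a multiple of the inverse conformal Laplacian of that metric. It is compact on $C(S^n)$ and on $L^1(\mu_j)$, and bounded from $L^n(\mu_j)$ to $C(S^n)$. The kernel of $1-pG_j$ is spanned by the $Y_{ja}$. Hence, in the norm of either $C(S^n)$ or $L^1(\mu_j)$,

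$$\psi-pG_j\psi=f+c\cdot Y_j\quad\Longrightarrow\quad\|\psi\|+|c|\le C\Big(\|f\|+\Big|\int\psi Y_j\,d\mu_j\Big|\Big). \tag{2.1}$$

For $j\ne l$ set

$$\epsilon_{jl}=\left(\frac{\lambda_j\lambda_l}{\lambda_j^2+\lambda_l^2+|\xi_j-\xi_l|^2}\right)^{N/2},\qquad \epsilon_j=\sum_{l\ne j}\epsilon_{jl},\qquad \hat\epsilon_{jl}=\int\frac{U_l}{U_j}\,d\mu_j .$$

Both $\epsilon_{jl}$ and $\hat\epsilon_{jl}$ are symmetric and Möbius invariant. Move the pair to $z_j=(1,0)$ and $z_l=(s,0)$ with $s\le 1$. Then

$$\frac{U_l}{U_j}=s^{N/2}\left(\frac{1+|y|^2}{s^2+|y|^2}\right)^{N/2}.$$

With $q=(n-1)/N>1$, this gives

$$\|U_l/U_j\|_{L^q(\mu_j)}\le C\epsilon_{jl},\qquad \|t_j\|_{L^q(\mu_j)}\le C\epsilon_j,\qquad \hat\epsilon_{jl}=\Phi(\epsilon_{jl}). \tag{2.2}$$

By dominated convergence, $\Phi$ is $C^1$ near $0$ with $\Phi(0)=0$ and $\Phi'(0)=b>0$. The *total interaction* is

$$B=(p+1)\,b\sum_{j<l}\epsilon_{jl}.$$

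**§ 2b. A pointwise bound for the interaction.**

**Lemma 2.3.** *Let $E=\sigma^p-\sum_jU_j^p$. Then $0\le G(E)\le CB^{2/(n+2)}\sigma$.*

**Proof.** The Kelvin transform centered at $y_0$ sends bubbles to bubbles and preserves each $\epsilon_{jl}$. It turns $G(E)(y_0)$ into $c_n\int E$, and $\sigma(y_0)$ into $M=\sum\lambda_j^{N/2}$. So it suffices to prove $\int E\le CB^{2/(n+2)}M$ for every configuration with $B$ small.

Let $\Pi=\sum_{j\ne l}U_jU_l$. One of $\lambda_j^2+|y-\xi_j|^2$ and $\lambda_l^2+|y-\xi_l|^2$ is at least a quarter of $\lambda_j^2+\lambda_l^2+|\xi_j-\xi_l|^2$. Therefore

$$\Pi\le C\sum_j\epsilon_j|y-\xi_j|^{-N},\qquad \sigma\le\sum_j\lambda_j^{N/2}|y-\xi_j|^{-N}. \tag{2.4}$$

The weak space $L^{n/N,\infty}$ is normable, and $\Pi\le\sigma^2$. So

$$|\{\Pi>s^2\}|\le C\min\{M/s,\ B/s^2\}^{n/N}.$$

Multiply by $s^{p-1}$ and integrate, splitting at $s=B/M$. This gives $\int\Pi^{p/2}\le CMB^{2/N}$.

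With $\tau=\sigma-\max_jU_j$ we have $\Pi\ge\sigma\tau\ge\tau^2$. Hence $E\le p\sigma^{p-1}\tau\le p\sigma^{p-1}\Pi^{1/2}$. Hölder's inequality gives

$$\int E\le C\Big(M+\int E\Big)^{1-1/p}\big(MB^{2/N}\big)^{1/p}.$$

For small $B$ this forces $\int E\le M$, and the lemma follows. □

We deduce the expansion

$$\sigma^p=U_j^p+p\,t_jU_j^p+\sum_{l\ne j}U_l^p+\mathcal E_j,\qquad\int|\mathcal E_j|\,U_j=o(\epsilon_j). \tag{2.5}$$

Indeed, $\mathcal E_j=U_j^p\varphi(t_j)+E^{(j)}$. Here $\varphi(t)=(1+t)^p-1-pt-t^p$, and $E^{(j)}$ is the function $E$ of the configuration without $z_j$. By Lemma 2.3,

$$\int E^{(j)}U_j=\int G(E^{(j)})U_j^p=o(\epsilon_j).$$

In particular $\int t_j^p\,d\mu_j\le C\epsilon_j$. For each $\eta>0$ we have $|\varphi(t)|\le\eta(t+t^p)+C_\eta t^q$. Now (2.2) gives (2.5). We also record the consequence

$$\int(\sigma^p-U_j^p)\,U_j\le C\epsilon_j. \tag{2.6}$$

**§ 2c. The reduction.** Put $\alpha_j=K(\xi_j)^{-1/(p-1)}$ and $D_j=\int|K-K(\xi_j)|\,d\mu_j$.

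**Proposition 2.7.** *There is $\delta_0>0$ with the following property. If $\max_j(\lambda_j+|\xi_j|)+B$ is small, there is a unique $(\phi,c)\in C(S^n)\times\mathbb R^{k(n+1)}$ with $\|\phi-1\|_\infty+\max|c_j|\le\delta_0$ such that $v=\phi\sigma$ satisfies*

$$v=G(Kv^p)+\sum_j(c_j\cdot Y_j)U_j,\qquad\int v\,U_j^pY_j=0\quad(1\le j\le k). \tag{2.8}$$

*It depends on $\mathbf z$ in a $C^1$ manner. Moreover $\|\phi-1\|_\infty+\max|c_j|=o(1)$, and*

$$\|\phi-\alpha_j\|_{L^1(\mu_j)}+|c_j|\le C(D_j+\epsilon_j). \tag{2.9}$$

**Proof.** Let $\chi_j=U_j/\sigma$. Then (2.8) reads $\mathcal N(\phi,c)=0$, where

$$\mathcal N=\Big(\phi-\sum_j\chi_j\big[G_j(K\phi^p)+c_j\cdot Y_j\big]-\frac{G(K\phi^pE)}\sigma,\ \ \Big\{\int\phi(1+t_j)Y_j\,d\mu_j\Big\}_j\Big).$$

Use maximum norms, and consider the model operator

$$\mathcal T(\psi,c)=\Big(\psi-\sum_j\chi_j\psi_j,\ \Big\{\int\psi Y_j\,d\mu_j\Big\}_j\Big),\qquad\psi_j=pG_j\psi+c_j\cdot Y_j .$$

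Suppose $\mathcal T(\psi,c)=(f,d)$, and let $M=\max\|\psi_j\|_\infty$. Then $|\psi-\psi_j|\le|f|+2(1-\chi_j)M$. Also $\|1-\chi_j\|_{L^n(\mu_j)}\le C\epsilon_j^{1/n}$. Apply (2.1) to

$$\psi_j-pG_j\psi_j=pG_j(\psi-\psi_j)+c_j\cdot Y_j .$$

We get $M+\max|c_j|\le C(\|f\|_\infty+\max|d_j|)+o(1)M$. Since $\mathcal T$ is a compact perturbation of the identity, it is invertible, with a bound independent of $k$.

We have $\|K-1\|_{L^n(\mu_j)}=o(1)$. With Lemma 2.3 and (2.2), this gives

$$\mathcal N(1,0)=o(1),\qquad \|D\mathcal N(\phi,c)-\mathcal T\|\le C\|\phi-1\|_\infty+o(1).$$

The contraction principle gives existence, uniqueness and smallness. The functions $U_j/U_{1,0}$ and $Y_j$ depend smoothly on $z_j$ as elements of $C(S^n)$. So the implicit function theorem gives $C^1$ dependence.

To prove (2.9), divide the first equation in (2.8) by $U_j$. By (2.2) and (2.6),

$$\phi=G_j(K\phi^p)+c_j\cdot Y_j+O(\epsilon_j)\ \text{ in }L^1(\mu_j),\qquad\int\phi Y_j\,d\mu_j=O(\epsilon_j).$$

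Moreover, pointwise,

$$K\phi^p=\alpha_j+(p+o(1))(\phi-\alpha_j)+(1+o(1))(K-K(\xi_j)). \tag{2.10}$$

Now apply (2.1) in $L^1(\mu_j)$ to $\phi-\alpha_j$. □

## § 3. The reduced energy.

With $v$ as in Proposition 2.7, define

$$I(v)=\frac1{2nN}\int|\nabla v|^2-\frac1{p+1}\int Kv^{p+1},\qquad F(\mathbf z)=(p+1)\Big(\frac{I(v)}\omega-\frac kn\Big).$$

By (2.8), $v$ is a $C^1$ function of $\mathbf z$ in the norm $\|\nabla v\|_{L^2}$, and $I'(v)\psi=p\sum_jc_j\cdot\int U_j^pY_j\psi$. Differentiating the constraints, we find for any derivative $\partial$ in the variable $z_j$

$$\partial I(v)=-p\,c_j\cdot\int v\,\partial(U_j^pY_j). \tag{3.1}$$

**§ 3a. Expansions.** Let $\mathcal A_j=\int(1-K)\,d\mu_j$.

**Proposition 3.2.** *We have $|c_j|\le C\lambda_j|\nabla_{z_j}F|$, and*

$$F=\sum_j\mathcal A_j-B+o\Big(\sum_j(|\mathcal A_j|+D_j)+B\Big), \tag{3.3}$$

$$\lambda_j\partial_{\lambda_j}F=\lambda_j\partial_{\lambda_j}(\mathcal A_j-B)+o(D_j+\epsilon_j). \tag{3.4}$$

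**Proof.** Let $s\in\{p,p+1\}$. The factor $K\phi^s$ is $1+o(1)$ in every $L^r(\mu_l)$ with $r<\infty$. So (2.5), (2.2) and Hölder's inequality give

$$\omega^{-1}\int K\phi^s\sigma^pU_j=\int K\phi^s d\mu_j+(p+1)\int t_j\,d\mu_j+o(\epsilon_j),$$

$$\omega^{-1}\int K\phi^s\sigma^pU_jY_j=\int K\phi^sY_j\,d\mu_j+2p\int t_jY_j\,d\mu_j+o(\epsilon_j).$$

In the second line we used $\int U_l^pU_jY_j=p\int U_lU_j^pY_j$.

Multiply (2.8) by $pU_j^pY_j$ and integrate. By (2.9), (2.10) and the constraint,

$$\int K\phi^pY_j\,d\mu_j=\int KY_j\,d\mu_j-p\int t_jY_j\,d\mu_j+o(D_j+\epsilon_j).$$

Hence

$$-\frac{p}{n+1}\,c_j=\int KY_j\,d\mu_j+p\int t_jY_j\,d\mu_j+o(D_j+\epsilon_j).$$

Replacing $v$ by $U_j$ in (3.1), and using $\int|v-U_j|U_j^p=o(1)$, we get

$$\lambda_j\nabla_{z_j}I=\frac{pN\omega}{2(n+1)}\,c_j+o(|c_j|).$$

This proves the bound on $c_j$. It also proves (3.4), by (2.2) and the identities

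$$\lambda_j\nabla_{z_j}\mathcal A_j=-n\int KY_j\,d\mu_j,\qquad \lambda_j\nabla_{z_j}\sum_{l\ne j}\hat\epsilon_{jl}=\frac{pN}2\int t_jY_j\,d\mu_j .$$

For (3.3), put $\bar\phi_j=\int(\phi-1)\,d\mu_j$ and $\bar t_j=\int t_j\,d\mu_j$. We omit errors of size $o(|\mathcal A_j|+D_j+\epsilon_j)$. By (2.9), $\int K\phi^sd\mu_j=1-\mathcal A_j+s\bar\phi_j$. Testing (2.8) with $U_j^p$ gives $(p-1)\bar\phi_j=\mathcal A_j-p\,\bar t_j$. Since $I'(v)v=0$,

$$\frac{nI(v)}\omega=\omega^{-1}\int Kv^{p+1}=\sum_j\big[1-\mathcal A_j+(p+1)(\bar\phi_j+\bar t_j)\big]=k+\frac N2\sum_j\mathcal A_j-\frac n2\sum_j\bar t_j .$$

This is (3.3). □

**§ 3b. A Pohozaev formula for Lipschitz vector fields.** We shall move bubbles over distances much larger than their scales. The error in the next formula depends only on the derivative of the motion.

**Proposition 3.5.** *Let $X$ be a Lipschitz vector field on $\mathbb R^n$ and $\tau\in\mathbb R$. Put $\hat X=\sum_j\big(X(\xi_j)\cdot\nabla_{\xi_j}+\tau\lambda_j\partial_{\lambda_j}\big)$. Then*

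$$\hat XF=-\omega^{-1}\int(X\cdot\nabla K)\,v^{p+1}+O\Big(\|\nabla X-\tau\,\mathrm{Id}\|_\infty\Big(\sum_jD_j+B\Big)\Big).$$

**Proof.** Let $\mathcal L_Xv=X\cdot\nabla v+\frac{\mathrm{div}X}{p+1}v$ and $f=Kv^p+p\sum(c_j\cdot Y_j)U_j^p$, so that $v=Gf$. Symmetrization gives

$$\mathcal Q_X(f):=\int f\,\mathcal L_XGf=\iint G(y,y')\,H_X(y,y')\,f(y)f(y'),$$

$$H_X=\frac{\mathrm{div}X(y)+\mathrm{div}X(y')}{2(p+1)}-\frac N2\,\frac{(X(y)-X(y'))\cdot(y-y')}{|y-y'|^2}. \tag{3.6}$$

The kernel vanishes for translations and dilations. So $|H_X|\le C\Theta$, where $\Theta=\|\nabla X-\tau\,\mathrm{Id}\|_\infty$. Integration by parts gives

$$\mathcal Q_X(f)=-\frac1{p+1}\int(X\cdot\nabla K)v^{p+1}+p\sum_jc_j\cdot\int U_j^pY_j\,\mathcal L_Xv. \tag{3.7}$$

The same computation with $K\equiv1$ shows that $\mathcal Q_X(U_j^p)=0$.

Write $f=\sum\alpha_jU_j^p+f'$, where

$$f'=\sum_j\big(K\phi^p-\alpha_j+p\,c_j\cdot Y_j\big)U_j^p+K\phi^pE.$$

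By (2.2), (2.6), (2.9) and (2.10), $\int|f'|\sigma\le C(\sum D_j+B)$. Also $|f|+|f'|\le C\sigma^p$ and $G(\sigma^p)\le2\sigma$. The cross terms between different $U_j^p$ contribute at most $C\Theta B$. Hence

$$|\mathcal Q_X(f)|\le C\Theta\Big(\sum_jD_j+B\Big). \tag{3.8}$$

Let $X_j(y)=X(\xi_j)+\tau(y-\xi_j)$. Scaling shows that $\hat X(U_j^pY_j)=\mathcal L_{X_j}^*(U_j^pY_j)$, where $*$ denotes the formal adjoint. So (3.1) gives

$$\hat XI=-p\sum_jc_j\cdot\int U_j^pY_j\,\mathcal L_{X_j}v.$$

Finally $|\mathcal L^*_{X-X_j}(U_j^pY_j)|\le C\Theta\,U_j^p$. Replacing $X_j$ by $X$ therefore costs at most $C\Theta\sum|c_j|$. Combine this with (3.7), (3.8) and (2.9). □

## § 4. Vector fields near the saddle.

In §§ 4–5 we assume (1.5)–(1.7). Let $(\zeta_j,x_j)$ be the coordinates of $\xi_j$. Put

$$s_j=\lambda_j^2+|\zeta_j|^2+|x_j|^\ell,\quad S=\sum s_j,\quad L=b_0\sum\lambda_j^2,\quad Z=\sum|\zeta_j|^2,\quad\Gamma=\sum g(x_j).$$

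Here $b_0=-\frac{\Delta K(0)}{2n\omega}\int|y|^2U_{1,0}^{p+1}>0$. With $\gamma$ as in (1.9), set

$$a=k^{1-\gamma}\log k,\qquad\mathcal O=\{\mathbf z:\ S<3a,\ B<C_1a\}.$$

The constant $C_1$ is chosen so that $L+Z-\Gamma\le C_1a/2$ whenever $S\le3a$.

From now on $o(1)$ refers to $k\to\infty$. It is uniform over configurations of at most $k$ bubbles with $S\le 3a$ and $B\le C_1a$. For these, $\sum\lambda_j\le(3ka)^{1/2}=o(1)$, because $\gamma>2$. Taylor's formula gives

$$\mathcal A_j=b_0\lambda_j^2+|\zeta_j|^2-g(x_j)+o(s_j),\qquad\lambda_j\partial_{\lambda_j}\mathcal A_j=(2b_0+o(1))\lambda_j^2,\qquad D_j\le C\lambda_js_j^{1/2}. \tag{4.1}$$

So (3.3) becomes

$$F=L+Z-\Gamma-B+o(S+B). \tag{4.2}$$

**§ 4a. Moving the centers.**

**Lemma 4.3.** *For each $\eta>0$ there are fields $\hat X_0,\hat X_1$ as in Proposition 3.5, with $|\hat X_0S|+|\hat X_1S|\le CS$, such that*

$$\hat X_0F\le2L+2Z-\ell\,\Gamma+(\eta+o(1))(S+B),\qquad\hat X_1F\le-cS+C(L+B).$$

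*The field $\hat X_1$ and the constants do not depend on $\eta$.*

**Proof.** The Euler field $\zeta\cdot\partial_\zeta+x\cdot\partial_x$ equals $y+O(|y|^2)$. Glue it to $y$ outside a small ball. We get a smooth $X_0$ with $\|\nabla X_0-\mathrm{Id}\|_\infty$ as small as we wish. Take $\tau=1$.

The function $\psi=X_0\cdot\nabla K$ is smooth on $S^n$. Near $0$ it equals $-2|\zeta|^2+\ell g(x)+O(|x|^{\ell+1})$. Hence

$$-\int\psi\,\phi^{p+1}d\mu_j=2b_0\lambda_j^2+2|\zeta_j|^2-\ell g(x_j)+o(s_j).$$

The function $\sigma^{p+1}-\sum U_j^{p+1}$ is non-negative, and its integral is at most $CB$ by (2.6). It is also bounded by $C\sigma^{p-1}\Pi$. So by (2.4) its integral outside any fixed ball about $0$ is $o(B)$. As $\psi(0)=0$, it contributes $o(B)$ to $\int\psi v^{p+1}$. Proposition 3.5 now gives the first inequality.

Next let $X_1=\chi\,(-\zeta\cdot\partial_\zeta+|x|^{2-\ell}\nabla g\cdot\partial_x)$ and $\tau=0$. Here $\chi\ge0$ is a cut-off function with small support, equal to one near $0$. The field is Lipschitz, and $X_1\cdot\nabla K\ge c\chi(|\zeta|^2+|x|^\ell)$. Therefore $\int(X_1\cdot\nabla K)v^{p+1}\ge cS$. Use Proposition 3.5 and $\sum D_j\le C(LS)^{1/2}$.

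The bounds on $\hat X_0S$ and $\hat X_1S$ are immediate in the coordinates $(\zeta,x)$. □

**§ 4b. Changing the scales.** Let $w>0$ be non-increasing, $w_j=w(\lambda_j)$, and $W=\sum w_j\lambda_j\partial_{\lambda_j}$. For a pair with $\lambda_j\le\lambda_l$, put

$$\theta=\frac{\lambda_l^2}{\lambda_j^2+\lambda_l^2+|\xi_j-\xi_l|^2}\in(0,1).$$

Direct differentiation gives

$$W\epsilon_{jl}=\frac N2\,\epsilon_{jl}\big[(1+o(1))w_j+(1-2\theta)w_l\big],\qquad\epsilon_{jl}^{2/N}=\theta\,\frac{\lambda_j}{\lambda_l}. \tag{4.4}$$

Let $W_1$ be the field with $w=\lambda^{-1/2}$. Then $\theta w_l\le\epsilon_{jl}^{1/N}w_j=o(w_j)$. By (3.4) and (4.1),

$$W_1F\le C\sum_j(\lambda_js_j)^{1/2}-c\sum_j\epsilon_j\lambda_j^{-1/2}. \tag{4.5}$$

**§ 4c. The confining field.**

**Proposition 4.6.** *There is $c_1>0$ such that, for large $k$, some locally Lipschitz field $V$ on $\mathcal O$ satisfies*

$$VF\le F-c_1S+o(a),\qquad VS\le Ca,\qquad V\lambda_j\ge0.$$

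**Proof.** Put $\Lambda=(3a)^{1/2}$ and $\lambda_*=(a/k)^{1/2}/\log k$. Let $W_0$ be the field with weight

$$w(\lambda)=1+\frac N{\log(1/a)}\,\log\frac{\Lambda}{\max\{\lambda,\lambda_*\}}.$$

On $\mathcal O$ we have $1\le w_j\le1+\frac N{2(\gamma-1)}+o(1)$.

Up to $o(1)$, the bracket in (4.4) equals $(w_j-w_l)+2(1-\theta)w_l$. This is always non-negative. If $\lambda_*\le\lambda_j\le\lambda_l$, then $\epsilon_{jl}\le Ca$ and $\theta\log\theta\ge-1$ give

$$w_j-w_l\ge\theta(w_j-w_l)=\theta\,\frac{2\log(1/\epsilon_{jl})+N\log\theta}{\log(1/a)}\ge2\theta-o(1).$$

For such pairs the bracket is therefore at least $2-o(1)$, that is, $W_0\epsilon_{jl}\ge(N-o(1))\epsilon_{jl}$.

The remaining pairs are handled by $W_1$. Hölder's inequality gives

$$\lambda_*^{1/2}\sum_j(\lambda_js_j)^{1/2}\le\lambda_*^{1/2}k^{1/4}S^{3/4}=o(a).$$

So (4.5) yields $\lambda_*^{1/2}W_1F\le o(a)-c\sum_{\lambda_j\le\lambda_*}\epsilon_j$.

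Set $W=W_0+C_2\lambda_*^{1/2}W_1$, with $C_2$ a large constant. By (3.4) and (4.1),

$$WF\le\Big(2+\frac N{\gamma-1}\Big)L-NB+o(a),\qquad WS\le Ca. \tag{4.7}$$

By (1.9),

$$1-\frac2\ell-\frac2N-\frac1{\gamma-1}=\frac{\gamma-2}{\gamma(\gamma-1)}=:c_2>0.$$

Combining (4.2), (4.7) and Lemma 4.3, we obtain

$$\Big(\frac1\ell\hat X_0+\frac1NW\Big)F\le F-c_2L+\eta(S+B)+o(a).$$

Now take $V=\frac1\ell\hat X_0+(\frac1N+\eta_1)W+\eta_2\hat X_1$. The term $\eta_1W$ contributes at most $C\eta_1L-N\eta_1B+o(a)$. The term $\eta_2\hat X_1$ contributes at most $C\eta_2(L+B)-c\eta_2S$. Choose $\eta_1\ll c_2$, then $\eta_2\ll\eta_1$, then $\eta\ll\eta_2$. □

## § 5. Linking and the proof of Main Theorem 1.8.

Fix $k$ large, and then a number $\kappa>0$ which is small depending on $k$. Call a configuration *active* if it lies in $\mathcal O$ and has $F>\kappa/4$.

**§ 5a. A family of chains.** Since $\nabla g\ne0$ off the origin, $0$ is not a critical value of $g$ on the unit sphere. Fix $\delta>0$ so small that

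$$\Omega_\delta=\{|x|=1,\ g\ge\delta\}\ \subset\ \Omega\ \subset\ \mathcal C=\{x\in\mathbb R^m:\ g(x)>-\delta|x|^\ell\}$$

are homotopy equivalences. Fix $e_*\in\Omega_\delta$, and put $T=(3a)^{1/\ell}$. For $e\in\Omega_\delta$ define the broken line

$$x(e,h)=he\ \ (0\le h\le T),\qquad x(e,h)=|h|\,e_*\ \ (-T\le h\le0).$$

Define $\lambda_\pm$ by $\lambda_+^2=k^{-\gamma}(\log k)^{1/2}$ and $b_0k\lambda_-^2=\kappa/10$. Let

$$Q=\Omega_\delta\times[-T,T]\times Q',\qquad Q'=[0,1]^{k-1}\times[\lambda_-,\lambda_+],$$

with coordinates $(e,h_1,r_2,\dots,r_k,\lambda)$. Put $h_j=(1-r_j)h_{j-1}-r_jT$. Define $\mathbf z^0$ on $Q$ by

$$\zeta_j=0,\qquad x_j=x(e,h_j),\qquad \lambda_j=\lambda.$$

On this family $\Gamma\ge\delta\sum|x_j|^\ell$. So, where $\mathbf z^0\in\mathcal O$, formula (4.2) gives $F\le2L-\frac12(\Gamma+B)$. Hence

$$F+S\le CL=o(a)\quad\text{at active points of the family.} \tag{5.1}$$

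No point of $\Omega_\delta\times\partial([-T,T]\times Q')$ is active. We check the faces in turn.

- If $h_1=\pm T$ or $r_j=1$, then $S\ge3a$.
- If $r_j=0$, two bubbles coincide and $B\ge c$.
- If $\lambda=\lambda_-$, then $F\le\kappa/5$.
- If $\lambda=\lambda_+$, define $R$ by $R^\ell=10b_0\lambda_+^2/\delta$. When at least $k/2$ indices have $|h_j|\ge R$, we get $\Gamma\ge5L$. Otherwise at least $k/5$ consecutive pairs of centers are within $CR/k$ of each other. Then $B\ge ck\min\{1,(k\lambda_+/R)^N\}$. By (1.9), $(k\lambda_+/R)^N=c\lambda_+^2(k^\gamma\lambda_+^2)^{N/\gamma}$, so $B\ge5L$. In both cases $F<0$.

**§ 5b. The linking property.**

**Lemma 5.2.** *Let $\mathbf z$ be a continuous family on $Q$. Suppose $\mathbf z=\mathbf z^0$ wherever $\mathbf z^0$ is not active, and $\mathbf z\in\mathcal O$ elsewhere. Then at some point $\mathbf z\in\mathcal O$ and $F(\mathbf z)>\kappa/2$.*

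**Proof.** By (1.7) we can choose $\beta$ with $1/\ell<\beta<1/\ell_n$. Put $\rho=\kappa^\beta$. Along $\mathbf z$ define $f=(f_1,\dots,f_k)$ by

$$f_1=L-\kappa,\qquad f_j=|x_j-x_{j-1}|-4^{-j}\rho\,\frac{|x_j-Te_*|}T\quad(j\ge2).$$

Then $f_1<0$ where $\lambda=\lambda_-$, and $f_1>0$ where $\lambda=\lambda_+$. For $j\ge2$ we have $f_j\le0$ where $r_j=0$, and $f_j\ge0$ where $r_j=1$.

We claim that $f$ has a zero at which $x_1\notin\mathcal C$. Adding $\eta(r_j-\frac12)$ to $f_j$, and letting $\eta\to0$ afterwards, we may assume that all these inequalities are strict.

By (1.6) there is a non-zero class $\alpha\in H^*(\mathcal C)$ which vanishes on the point $e_*$. Let $\partial\alpha\in H^*(\mathbb R^m,\mathcal C)$ be its coboundary. Put $Q_1=\{h_1=\pm T\}$ and $Q_2=\Omega_\delta\times[-T,T]\times\partial Q'$.

On the two parts of $Q_1$ we have $x_1=Te$ and $x_1=Te_*$. By naturality, $x_1^*\partial\alpha\in H^*(Q,Q_1)$ is the product of $\alpha|_{\Omega_\delta}$ with a generator of $H^1([-T,T],\{\pm T\})$.

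Let $\iota$ generate $H^k(\mathbb R^k,\mathbb R^k\setminus0)$. By the sign conditions, $f^*\iota\in H^k(Q,Q_2)$ is the pull-back of a generator of $H^k(Q',\partial Q')$. The Künneth formula shows that

$$x_1^*\partial\alpha\smile f^*\iota\ne0\quad\text{in }H^*(Q,Q_1\cup Q_2).$$

The two classes lift to classes relative to the open sets $\{x_1\in\mathcal C\}$ and $\{f\ne0\}$. If these sets covered $Q$, the product would vanish. This proves the claim.

Consider such a zero. All $|x_j|\le T$, so $|x_j-x_1|\le\rho$. Since $x_1\notin\mathcal C$, we have $|x_1-Te_*|\ge cT$. For small $\kappa$, the numbers $|x_j-Te_*|$ are therefore within ten percent of $|x_1-Te_*|$. The steps $|x_j-x_{j-1}|$ decrease geometrically, and so $|x_j-x_l|\ge c\,4^{-k}\rho$ for $j\ne l$. Thus

$$B\le C_k(\kappa^{1/2}/\rho)^N,\qquad g(x_j)\le-\tfrac\delta2|x_j|^\ell+C\rho^\ell .$$

By the choice of $\beta$, $(B+k\rho^\ell)/\kappa\to0$ as $\kappa\to0$.

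This configuration lies in $\mathcal O$. Otherwise it equals $\mathbf z^0$, so $Z=0$ and $x_1=0$. Then $S+B\le C\kappa$, which puts it in $\mathcal O$ after all. Now (4.2) gives $F\ge\frac34L-C(B+k\rho^\ell)>\kappa/2$. □

**§ 5c. Deformation.** Put

$$|dF|=\sum_j\big(|\nabla_{\xi_j}F|+\lambda_j(\partial_{\lambda_j}F)^++(\partial_{\lambda_j}F)^-\big),$$

$$\mathcal R=\{\mathbf z\in\mathcal O:\ S\le2a,\ F\ge\kappa/4\}.$$

**Lemma 5.3.** $\inf_{\mathcal R}|dF|=0$.

**Proof.** Suppose the infimum is $2\eta>0$. A partition of unity gives a smooth field $V'$ with

$$|V'\xi_j|\le1,\qquad-\lambda_j\le V'\lambda_j\le1,\qquad V'F\le-\eta\ \text{ on }\mathcal R.$$

Take smooth functions $\chi_1,\chi_2$ with values in $[0,1]$. Let $\chi_1=0$ below $\kappa/4$ and $\chi_1=1$ above $\kappa/2$. Let $\chi_2=0$ below $a$ and $\chi_2=1$ above $3a/2$. Move the family $\mathbf z^0$ by the flow of

$$\chi_1(F)\,\big[(1-\chi_2(S))V'+\chi_2(S)V\big].$$

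By (4.2), $F<0$ near $B=C_1a$. So the field extends by zero to a locally Lipschitz field on $\{S<3a\}$. Points with $S\ge3a$ are kept fixed.

Only active points move, and by (5.1) they start with $F+S=o(a)$. By Proposition 4.6, $VF\le-c_1a/2$ when $S\ge a$ and $F=o(a)$. Hence $F$ does not increase along these trajectories.

While $S\ge3a/2$ we have $\dot S\le-C\dot F$. The total drop of $F$ is $o(a)$, so $S$ never reaches $2a$. Also $\dot\lambda_j\ge-\lambda_j$. Thus the trajectories exist for all time and stay in $\mathcal R$.

While $F\ge\kappa/2$, it decreases at a fixed positive rate. After a finite time the family satisfies $F\le\kappa/2$ wherever it lies in $\mathcal O$. This contradicts Lemma 5.2. □

**§ 5d. Passing to a solution: proof of (a).** Keep $k$ fixed, and take a sequence in $\mathcal R$ with $|dF|\to0$. Modulo a subsequence, all $\lambda_j$ and $\xi_j$ converge. By Proposition 3.2, $c_j\to0$.

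The scales cannot all tend to zero. If they did, then $W_1F\ge-|dF|$ and (4.5) would give $B\to0$. Next, $|\hat X_1F|\le C|dF|$ and Lemma 4.3 would give $S\to0$. Then $F\to0$, contrary to $F\ge\kappa/4$.

Let $J\ne\emptyset$ be the set of indices whose scales have positive limits. Let $\sigma_J$ be the sum of the limiting bubbles. The functions $v$ have bounded Dirichlet integrals. Modulo a subsequence they converge weakly and almost everywhere to a solution $v_k$ of (1.2), with

$$v_k=(1+o(1))\,\sigma_J\quad\text{on }\mathbb R^n.$$

This solution comes from a bounded positive weak solution on $S^n$, which is smooth.

The constraints in (2.8) with $j\in J$ pass to the limit. By uniqueness, $v_k$ is the function which Proposition 2.7 assigns to the limiting configuration, and its multipliers vanish. By (3.1), that configuration is a critical point of its reduced energy. It satisfies $S\le2a$ and $B\le C_1a$.

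Letting $k\to\infty$ proves (a). Since $\max v_k\to\infty$, there are infinitely many distinct solutions.

**§ 5e. The number of bubbles: proof of (b) and (c).** Consider the critical configurations just obtained. Order their scales so that $\lambda=\lambda_1\ge\lambda_2\ge\cdots$. Suppose that, along a subsequence,

$$\sum_j(\lambda_j/\lambda)^{1/2}\le C. \tag{5.4}$$

Then $L\le C\lambda^2$. By (4.5), $\sum\epsilon_j(\lambda/\lambda_j)^{1/2}\le C\lambda S^{1/2}$. By Lemma 4.3, $S\le C(L+B)$. Together these give

$$S+\sum_jD_j+\sum_j\epsilon_j(\lambda/\lambda_j)^{1/2}\le C\lambda^2. \tag{5.5}$$

*Proof of (c).* Suppose (1.4) holds along a subsequence. Evaluating it at $\xi_j$ gives $|\xi_j-y_i|\le C\lambda_j$. Since $\epsilon_{j,j+1}=o(1)$, it follows that $\lambda_{j+1}/\lambda_j=o(1)$ uniformly in $j$. So (5.4) holds. By (5.5),

$$\epsilon_1\le\sum_{j\ge2}\epsilon_j\le C\lambda^2(\lambda_2/\lambda)^{1/2}=o(\lambda^2).$$

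Then (3.4) and (4.1) give $0=\lambda_1\partial_{\lambda_1}F=(2b_0+o(1))\lambda^2$, a contradiction.

*Proof of (b).* The volume is at least a constant times $|J|$. Suppose $|J|$ is bounded along a subsequence. Then (5.4) and (5.5) hold. Put $R=\lambda^{2/\ell}$ and $d=\lambda^{2/\ell_n}$, so that

$$(\lambda/d)^N=R^\ell=\lambda^2,\qquad \lambda\ll d\ll R.$$

Let $y_0$ be the point with coordinates $(0,x_1)$. By (5.5), $|\xi_1-y_0|\le C\lambda$ and $|x_1|\le CR$. By the pigeonhole principle, there is $\rho$ comparable to $(dR)^{1/2}$ such that no center has distance from $y_0$ in $[\rho/4,4\rho]$.

Let $\chi$ be a cut-off function equal to one on $B_\rho(y_0)$ and supported in $B_{2\rho}(y_0)$, with $|\nabla\chi|\le C/\rho$. Put

$$X=\chi\,\big(\zeta\cdot\partial_\zeta+(x-x_1)\cdot\partial_x\big)=\chi\,(y-y_0)+X',\qquad\|\nabla X'\|_\infty\le C\rho.$$

With $f=Kv_k^p$, estimates (3.8) and (5.5) give $\mathcal Q_{X'}(f)=o(\lambda^2)$.

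For the field $\chi(y-y_0)$, the kernel (3.6) is bounded. It vanishes when both points are in $B_\rho(y_0)$, and when both are outside $B_{2\rho}(y_0)$. In any other case, either one point lies in $\{\rho/2\le|y-y_0|\le3\rho\}$, or the two points are more than $\rho$ apart. These cases contribute $O((\lambda/\rho)^n)$ and $O((\lambda/\rho)^N)$, both of which are $o(\lambda^2)$. Hence (3.7) gives

$$\int(X\cdot\nabla K)\,v_k^{p+1}=o(\lambda^2).$$

On the other hand, $X\cdot\nabla K\le\chi\,(-2|\zeta|^2+C\rho R^{\ell-1})$, and $\rho R^{\ell-1}=o(\lambda^2)$. The volume is bounded, and the first bubble gives $\int\chi|\zeta|^2v_k^{p+1}\ge c\lambda^2$. This is a contradiction, and Main Theorem 1.8 is proved. □

## § 6. Below the threshold: the proof of Theorem 1.10.

In this section $\mathcal K>0$. We use the theorem of Caffarelli, Gidas and Spruck [CGS]: a positive entire solution of $\Delta V+cV^p=0$, with $c>0$, is a multiple of a bubble. We also use the Pohozaev identity on a ball $\mathcal B$, for $X$ a translation or a dilation:

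$$\frac{nN}{p+1}\int_{\mathcal B}(X\cdot\nabla K)v^{p+1}=\int_{\partial\mathcal B}\Big(\partial_\nu v\,\mathcal L_Xv+\Big(\frac{nN}{p+1}Kv^{p+1}-\frac{|\nabla v|^2}2\Big)X\cdot\nu\Big). \tag{6.1}$$

The argument follows the blow-up method of [Li1]. We drop the index of the sequence and work modulo subsequences.

**§ 6a. A bubble with no higher neighbor.**

**Lemma 6.2.** *Let $y_0$ be a bounded sequence of points and $\lambda=v(y_0)^{-2/N}$. Suppose $\rho\le1$, $\rho/\lambda\to\infty$, and $v\le C_0v(y_0)$ in $B_\rho(y_0)$. Then there are $d\le\rho/8$, with $d/\lambda\to\infty$, and $\bar y=y_0+O(\lambda)$ such that:*

(i) *$v\ge cU_{\lambda,y_0}$ in $\mathbb R^n$, and $v\le CU_{\lambda,y_0}$ in $B_d(y_0)$;*

(ii) *$|\nabla K(\bar y)|\le C(\lambda/d)^N/d+C\lambda^2$;*

(iii) *either $d=\rho/8$ or $(\lambda/d)^N\le C\lambda^2$.*

**Proof.** Let $w(y)=\lambda^{N/2}v(y_0+\lambda y)$. It converges in $C^2_{\rm loc}$ to a multiple $V$ of a bubble. Put $m_0=\lim_{|y|\to\infty}|y|^NV$. Green's formula gives the lower bound in (i). For the spherical means it gives

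$$r^N\bar w(r)=nNc'_n\int\min\{1,r/|y|\}^N\,K(y_0+\lambda y)\,w^p\,dy, \tag{6.3}$$

where $c_n'=c_n/(nN)$. The same formula for $V$ shows that $r^N\bar V(r)\le m_0$.

Let $r\le\rho/(8\lambda)$ and $A_r=\{r/4\le|y|\le4r\}$. Suppose the maximum of $\mathrm{dist}(y,\partial A_r)^{N/2}w(y)$ over $A_r$ is at least $2^{N/2}$. Let it be attained at $y'$, and put $M=w(y')\le C_0$.

Then $w\le2^{N/2}M$ on the ball of radius $M^{-2/N}$ about $y'$. By the Harnack inequality, $w\ge cM$ on the concentric ball of half that radius. So $\int_{A_r}w^p\ge c/M\ge c/C_0$. Thus $A_r$ contributes at least a fixed amount $3\eta>0$ to (6.3).

Fix $r_0$ so large that $B_{r_0/4}$ eventually contributes at least $m_0-\eta$. Let $r_*$ be the first $r\in[r_0,\rho/(8\lambda)]$ with $r^N\bar w(r)=m_0+\eta$. If there is none, let $r_*=\rho/(8\lambda)$. Then $r_*\to\infty$. Put $d=\lambda r_*$.

For $r_0\le r\le r_*$, the maximum above must be less than $2^{N/2}$. The Harnack inequality then gives $w\le C\bar w(r)\le Cr^{-N}$ for $r/2\le|y|\le2r$. This proves (i). It also gives

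$$r_*^N\,w(r_*y)\to m_0|y|^{-N}+h(y)\quad\text{in }C^1_{\rm loc}(B_2\setminus0),$$

with $h$ harmonic in $B_2$. If $d<\rho/8$, then $h(0)=\eta$.

Let $\bar y$ be the center of mass of $v^{p+1}$ on $\mathcal B=B_d(y_0)$. Apply (6.1) with $X$ a constant unit vector. The left side is

$$\frac{nN}{p+1}\,X\cdot\nabla K(\bar y)\int_{\mathcal B}v^{p+1}+O(\lambda^2),$$

and the right side is $O((\lambda/d)^N/d)$. This proves (ii).

Now take $X=y-\bar y$. The left side is $O(\lambda^2)$. The right side is

$$(\lambda/d)^N\Big(-\frac{N^2}2|S^{n-1}|\,m_0\,h(0)+o(1)\Big).$$

This proves (iii). □

**§ 6b. One bubble at each blow-up point.** First we show that blow-up occurs only at critical points. Suppose it occurs at the center of a small closed ball $\mathcal B$ on which $\nabla K\ne0$. Let $y_0$ maximize $\mathrm{dist}(y,\partial\mathcal B)^{(N+1)/2}v(y)$, and let $\rho=\frac12\mathrm{dist}(y_0,\partial\mathcal B)$. Then $\lambda^N/\rho^{N+1}\to0$. Parts (ii) and (iii) give $\nabla K(\bar y)\to0$, a contradiction.

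Let $0$ be a blow-up point, and let $\overline{B_\delta}$ contain no other critical point. We record one consequence of Lemma 6.2. Suppose $y_0\to0$ and $(\lambda/d)^N\le C\lambda^2$. Then $d\ge d_*:=c\lambda^{2/\ell_n}$, and (ii) gives $|\nabla K(\bar y)|\le Cd_*^{\ell_n-1}$. Since $\ell<\ell_n$, the gradient hypothesis yields

$$|y_0|=o(d_*). \tag{6.4}$$

Let $y_0$ maximize $v$ on $\overline{B_\delta}$, and take $\rho=\delta/2$. Both alternatives in (iii) give $(\lambda/d)^N\le C\lambda^2$. So (6.4) holds, and by (i)

$$v\le C\lambda^{2-N/2}\quad\text{on }\partial B_{d_*}(y_0). \tag{6.5}$$

We claim that $|y-y_0|^{N/2}v$ is bounded on $\overline{B_\delta}$. If not, let $y_0'$ be its maximum point. Then $y_0'\to0$, and Lemma 6.2 applies there with $\rho'=|y_0'-y_0|/2$ and $\lambda'\ge\lambda$. By (i) for the first bubble, $2\rho'\ge d_*$. Hence $|y_0'|\ge\rho'$, by (6.4).

Compare (6.5) with the lower bound (i) for the second bubble. As $N\le4$,

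$$(\lambda')^{N/2}(\rho')^{-N}\le C\lambda^{2-N/2}\le C(\lambda')^{2-N/2}.$$

So both alternatives in (iii) give $(\lambda'/d')^N\le C(\lambda')^2$. Then (6.4) for the second bubble gives $|y_0'|=o(\rho')$. This contradiction proves the claim.

The Harnack inequality now holds uniformly on spheres about $y_0$. The spherical means of $v$ decrease. With (i) and (6.5), we obtain

$$v\le C\big(U_{\lambda,y_0}+\lambda^{(6-n)/2}\big)\quad\text{in }B_{\delta/2}.$$

There are finitely many blow-up points, so the volume is bounded.

**§ 6c. Compactness on $S^5$.** Let $n=5$ and suppose blow-up occurs. Let $\sigma$ be the sum of the bubbles found above, regarded as functions on $S^5$. Let $\lambda$ be their largest scale. By § 6b and the Harnack inequality, $u\le C(\sigma+\lambda^{1/2})$ on $S^5$.

Insert this bound twice into Green's formula on $S^5$, where $p=7/3$. We get

$$u\le C(\sigma+\lambda^{49/18})\le C\sigma,$$

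because $\sigma\ge c\lambda^{3/2}$. So $v\le CU_{\lambda,y_0}$ on a fixed ball about the blow-up point with scale $\lambda$. Take that point as the origin.

Apply (6.1) on this ball, with $X$ the dilation about the center of mass of $v^{p+1}$. The right side is $O(\lambda^3)$. By dominated convergence, the left side is $\lambda^2(c\,\Delta K(0)+o(1))$ with $c>0$. This is impossible when $\Delta K(0)\ne0$.

Hence the solutions are bounded above. At a maximum point, (1.1) gives $\max u\ge c$. The Harnack inequality and elliptic estimates now give compactness. □
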